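\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tr}{\operatorname{tr}}

\title[Slowly converging special Lagrangian singularities]{Slowly converging special Lagrangian singularities via isoparametric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct special Lagrangian, hence area-minimizing, submanifolds of $\C^N$ which approach a regular tangent cone only at a logarithmic rate. In the first part, the cones are conormal cones of focal submanifolds of isoparametric hypersurfaces with four distinct principal curvatures. In the second part, we lower the dimension to $N=9$ by using homogeneous cones, and we answer a question of Joyce: the Harvey--Lawson cones in $\C^8$ and $\C^9$ are not Jacobi integrable.
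\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a minimal submanifold of a Euclidean space with an isolated singularity at the origin. Suppose that $L$ has a tangent cone $C$ of multiplicity one which is \emph{regular}, meaning that its link $\Sigma$ is a compact embedded submanifold of the unit sphere. By a theorem of Simon \cite{Sim}, $C$ is the only tangent cone, and
$$d_L(r)=r^{-1}\sup\{\operatorname{dist}(z,C)\mid z\in L,\ |z|=r\}$$
tends to zero with $r$. If all Jacobi fields of $\Sigma$ are integrable, then $d_L(r)=O(r^{\alpha})$ for some $\alpha>0$, by Allard and Almgren \cite{AA}. In general one only has $d_L(r)=O(|\log r|^{-\alpha})$, even for area minimizers (\emph{cf.} \cite{ESV}). Adams and Simon \cite{AS} constructed minimal submanifolds with a logarithmic rate, but their method does not provide the minimizing property.

A Lagrangian submanifold of $\C^N$ is \emph{special Lagrangian} if its Lagrangian angle is constant. It is then calibrated, and so it minimizes area \cite{HL}. The infinitesimal deformations of a regular special Lagrangian cone $C$ as such a cone are the fields $J\nabla(r^2f)$, where $J$ is the complex structure and
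\begin{equation}\label{K}
f\in K:=\ker(\Delta_\Sigma+2N).
\end{equation}
The cone is \emph{Jacobi integrable} if each of these fields is the initial velocity of a smooth family of special Lagrangian cones. Under this hypothesis Joyce \cite[\S6]{J1} proved that a special Lagrangian singularity with tangent cone $C$ is \emph{conical}. This notion includes a power rate of convergence, and his deformation theory is built on it. So one would like to know whether the hypothesis, or the conclusion, can fail. We know of no earlier example of either failure, nor of an area minimizer which approaches a regular cone more slowly than every power of $r$.

Our first examples come from isoparametric hypersurfaces of $S^{N-1}$ with four distinct principal curvatures. By M\"unzner \cite{Mun}, the multiplicities are $m_1,m_2,m_1,m_2$, so that $N=2(m_1+m_2+1)$. Let $M_+$ be the focal submanifold of codimension $m_1+1$, and $UN_+$ its unit normal bundle. The \emph{conormal cone}
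$$C_+=\{\rho_1x+i\rho_2\xi\mid (x,\xi)\in UN_+,\ \rho_1,\rho_2\in\R\}\subset\C^N$$
is a regular special Lagrangian cone. It is an instance of the Harvey--Lawson construction over austere submanifolds (\cite{HL}, see also \cite{IKM}, \cite{BG}). We write $A\asymp B$ if $A/B$ lies between two positive constants.

\begin{thm}\label{thm1}
For each $m_1\ge2$ there is a number $j_0(m_1)$ with the following property. Suppose that $m_1+m_2+1=j(j+m_1)$ for an integer $j\geq2$.
\begin{itemize}
\item[(i)] If $m_1\geq10$ and $j\ge j_0(m_1)$, there is an embedded special Lagrangian submanifold $L$ of a punctured ball in $\C^N$ whose tangent cone at $0$ is $C_+$, with multiplicity one, and
$$d_L(r)\asymp|\log r|^{-1/2}\qquad(r\to0).$$
Its closure is an area-minimizing current without boundary in the ball.
\item[(ii)] If $2\le m_1\le 9$ and $j\ge j_0(m_1)$, or if $j=2$ and $m_1\geq1$, there is a special Lagrangian end $L$ asymptotic to $C_+$ with $d_L(r)\asymp(\log r)^{-1/2}$ as $r\to\infty$.
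\end{itemize}
In both cases $C_+$ is not Jacobi integrable.
\end{thm}

\begin{rem}
A symmetric Clifford system $\{P_0,\dots,P_m\}$ exists on $\R^{2l}$ whenever $l$ is a multiple of a certain power of two $\delta(m)$. For $l>m+1$, Ferus, Karcher and M\"unzner \cite{FKM} attach to it an isoparametric family with $(m_1,m_2)=(m,l-m-1)$. Taking $l=j(j+m)$ with $j$ a large multiple of $\delta(m)$, we get infinitely many examples for each $m\geq2$. No homogeneous isoparametric hypersurface has the multiplicities required in (i).
\end{rem}

Our description of $M_+$ follows the work of Qian, Tang and Yan \cite{QTY}. They proved that $M_+$ is Willmore by writing the Willmore equation in a frame adapted to the eigenspaces $V_+,V_-,V_0$ of a shape operator, and cancelling the contribution of $V_+$ against that of $V_-$. In the same frame, the special Lagrangian equation near $C_+$ reduces to a scalar equation depending only on $(m_1,m_2)$. The cancellation between $V_+$ and $V_-$ removes its quadratic terms, and the cubic terms can be computed.

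The dimensions in Theorem \ref{thm1}(i) are large. A similar separation of variables applies to certain homogeneous cones, where a quadratic term may survive. These include the \emph{Harvey--Lawson cone} $C^N_{HL}$, whose link is the torus
$$T^{N-1}=\{z\in\C^N\mid |z_1|=\dots=|z_N|=N^{-1/2},\ z_1\cdots z_N>0\}.$$
Joyce \cite[\S3]{J2} showed that for $N\geq3$, $N\ne8,9$, all of $K$ comes from $SU(N)$, so that $C^N_{HL}$ is Jacobi integrable. He asked about $N=8,9$, and expected a negative answer.

\begin{thm}\label{thm2}
\begin{itemize}
\item[(i)] Let $N\geq9$ be a multiple of $3$, or let $N\ge36$. There is an embedded special Lagrangian submanifold $L$ of a punctured ball in $\C^N$ with a regular tangent cone of multiplicity one at $0$ and
$$d_L(r)\asymp|\log r|^{-1}\qquad (r\to0).$$
Its closure is area-minimizing. For $N=9$ the cone is $C^9_{HL}$.
\item[(ii)] The cones $C^8_{HL}$ and $C^9_{HL}$ are not Jacobi integrable.
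\item[(iii)] For every $N\ge8$, some regular special Lagrangian cone in $\C^N$ is not Jacobi integrable.
\end{itemize}
\end{thm}

\begin{rem}
(1). The singularities in Theorems \ref{thm1}(i) and \ref{thm2}(i) are not conical in the sense of \cite{J1}. So the integrability hypothesis there cannot be dropped.

(2). The principle that an obstructed Jacobi field of the right sign causes slow convergence is due to \cite{AS}; see \cite{CCR} for the Yamabe flow. Our contribution is to find special Lagrangian cones with such a field, and to stay in the calibrated class. The dimensions $3\le N\le7$ are not treated here.
\end{rem}

\section{Isoparametric foliations and special Lagrangian cones}

\subsection{Preliminaries}
Throughout, $\Delta=\operatorname{div}\nabla$ and $t=-\log r$. The Lagrangian angle $\Theta$ is the argument, modulo $\pi$, of $dz_1\wedge\dots\wedge dz_N$ on a tangent frame.

Let $C$ be a regular special Lagrangian cone with angle $\Theta_0$. Let $\Psi_\e:C\setminus\{0\}\to\C^N$ be a smooth family of Lagrangian embeddings, homogeneous of degree one, with $\Psi_0$ the inclusion. The normal part of its initial velocity $V$ is $J\nabla(r^2f)$, where $2f=\langle V,Jz\rangle$ on $\Sigma$. The first variation of the angle is $(\Delta_\Sigma+2N)f$. In particular, $\langle V,Jz\rangle\in K$ if the angle is $\Theta_0+O(\e^2)$.

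\begin{lem}\label{obstruction}
Suppose that the angle of $\Psi_\e$ on $\Sigma$ is $\Theta_0+\e^q\psi+O(\e^{q+1})$ with $q\geq2$. If $\psi$ is not $L^2$-orthogonal to $K$, then $C$ is not Jacobi integrable.
\end{lem}

\begin{proof}
By the Legendrian neighbourhood theorem, the Lagrangian cones near $C$ are parametrized by small functions $f$ on $\Sigma$. The angle minus $\Theta_0$ is a smooth map $\mathcal F:C^{2,\alpha}\to C^{\alpha}$ near $0$, with $D\mathcal F(0)=\Delta_\Sigma+2N$. Let $\pi$ be the orthogonal projection onto $K$. For small $k\in K$ there is a unique small $w(k)\perp K$ with $(1-\pi)\mathcal F(k+w(k))=0$. Put $G(k)=\pi\mathcal F(k+w(k))$.

Assume that $C$ is Jacobi integrable, and let $k\in K$. The angle of the corresponding family of special Lagrangian cones has derivative zero at $\e=0$. So multiplication by unit complex numbers makes the angle equal to $\Theta_0$ without changing the initial velocity. This gives a curve $\e k+O(\e^2)$ of zeros of $G$. A lowest non-zero homogeneous Taylor term of $G$ would therefore vanish at every $k$. Hence the Taylor series of $G$ is zero.

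Now let $f_\e$ correspond to $\Psi_\e$, and write $f_\e=k_\e+w(k_\e)+e_\e$ with $k_\e=\pi f_\e$. From $(1-\pi)\mathcal F(f_\e)=O(\e^q)$ we get $e_\e=O(\e^q)$. Since $\pi D\mathcal F(0)=0$,
$$\pi\mathcal F(f_\e)=G(k_\e)+O(|\e|\,\|e_\e\|)=O(\e^{q+1}).$$
Thus $\pi\psi=0$, a contradiction.
\end{proof}

To produce slowly decaying solutions we use the centre manifold theorem in Hilbert spaces.

\vspace{2mm}\noindent
\textbf{Theorem} (\cite{Mie}, \cite[Chapter 2]{HI}). {\itshape
Let $\mathcal Z\subset\mathcal X$ be a dense continuous embedding of Hilbert spaces. Let $\mathcal A:\mathcal Z\to\mathcal X$ be bounded and linear, and let $\mathcal R:\mathcal Z\to\mathcal X$ be smooth near $0$, with $\mathcal R(0)=0$ and $D\mathcal R(0)=0$. Suppose that the spectrum of $\mathcal A$ in some strip around $i\R$ consists of finitely many imaginary eigenvalues of finite algebraic multiplicity, with spectral projection $\mathcal P$. Suppose also that $\|(i\omega-\mathcal A)^{-1}\|_{\mathcal X\to\mathcal X}=O(|\omega|^{-1})$ as $\omega\to\pm\infty$. Then for each $k\ge2$ there is a $C^k$ map $h:\mathcal P\mathcal X\to(1-\mathcal P)\mathcal Z$, defined near $0$, with $h(0)=0$ and $Dh(0)=0$, such that every small solution of
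$$\dot\eta=\mathcal A\eta+\mathcal P\mathcal R(\eta+h(\eta))$$
gives a solution $W=\eta+h(\eta)$ of $\dot W=\mathcal AW+\mathcal R(W)$.}
\vspace{2mm}

Let $X$ be a compact Riemannian manifold and $N\geq3$. Consider on $\R\times X$ an equation
\begin{equation}\label{model}
u_{tt}-(N+2)u_t+(\Delta_X+2N)u+Q(u)=0.
\end{equation}
Here $Q$ is a smooth function of the $2$-jet of $u$, independent of $t$, and vanishing to order $q\in\{2,3\}$ at the zero jets. Let $\Gamma$ be a compact group of isometries of $X$ with a character $\chi:\Gamma\to\{\pm1\}$. We assume that $Q$ commutes with the action $u\mapsto\chi(\gamma)\,u\circ\gamma$, and that the invariant part of $\ker(\Delta_X+2N)$ is spanned by one function $\vp\neq0$. Put
$$Q_q(\vp)=\lim_{\e\to0}\e^{-q}Q(\e\vp),\qquad c=\int_X\vp\,Q_q(\vp).$$

\begin{lem}\label{slow}
If $q=2$ and $c\neq0$, or if $q=3$ and $c<0$, then \eqref{model} has an invariant solution for $t$ near $+\infty$ of the form
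$$u=\e(t)\vp+O(\e(t)^2),\qquad|\e(t)|\asymp|t|^{-1/(q-1)}.$$
The derivatives of $\e$ and of the error term, up to any prescribed order, are $O(\e^2)$. If $q=3$ and $c>0$, the same holds for $t$ near $-\infty$.
\end{lem}

\begin{proof}
By the implicit function theorem we solve \eqref{model} for $u_{tt}$ near the zero jets:
$$u_{tt}=(N+2)u_t-(\Delta_X+2N)u-\widetilde Q(u,\nabla u,\nabla^2u,u_t,\nabla u_t).$$
Here $\widetilde Q$ is $Q$ with this value of $u_{tt}$ inserted. Take $W=(u,u_t)$, and let $\mathcal Z$ and $\mathcal X$ be the invariant parts of the Sobolev spaces $H^{s+2}\times H^{s+1}$ and $H^{s+1}\times H^s$, with $s$ large. Then $\mathcal R=(0,-\widetilde Q)$ is smooth from $\mathcal Z$ to $\mathcal X$ near $0$.

On the eigenspace $-\Delta_X=\nu$, the linear part $\mathcal A$ has the eigenvectors $(1,\beta_\pm)$, with the distinct real eigenvalues
$$\beta_\pm=\tfrac12\Big(N+2\pm\sqrt{(N-2)^2+4\nu}\Big).$$
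The angle in $\mathcal X$ between these eigenvectors tends to $\pi/2$ as $\nu\to\infty$. So $\mathcal A$ is similar to a self-adjoint operator with discrete spectrum, and the resolvent estimate holds. The eigenvalue $0$ occurs only for $\nu=2N$, and it is simple. On that eigenspace $\mathcal P(a\vp,b\vp)=(a-\frac b{N+2})(\vp,0)$.

On the centre manifold $W=\e(\vp,0)+O(\e^2)$, and hence $u_{tt}=O(\e^2)$. Therefore $\widetilde Q=\e^qQ_q(\vp)+O(\e^{q+1})$, and the reduced equation is
$$\dot\e=\frac{c}{(N+2)\int_X\vp^2}\,\e^q+O(\e^{q+1}).$$
Choose a small non-zero initial value, with $c\e<0$ if $q=2$. The solution has the stated decay. The estimates of the derivatives follow by the chain rule, for $k$ and $s$ large enough.
\end{proof}

\begin{lem}\label{geometry}
Let $\e(t)$ be as in Lemma \ref{slow}. Let $\Psi$ be a special Lagrangian immersion of the corresponding end of $C\setminus\{0\}$ such that
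$$r^{-1}\Psi(r\sigma)=\sigma+\e(t)V(\sigma)+O(\e(t)^2),\qquad\sigma\in\Sigma,$$
in $C^2$ with respect to $(t,\sigma)$, where $\langle V,J\sigma\rangle\not\equiv0$. After the end is shrunk, the image $L$ is embedded, it converges to $C$ with multiplicity one, and $d_L(r)\asymp|\log r|^{-1/(q-1)}$. If the end is at the origin, the closure of $L$ in a small ball is an area-minimizing current without boundary in that ball.
\end{lem}

\begin{proof}
Since $\Sigma$ is compact and embedded, $L$ is a normal graph over an end of $C$, and its scale-invariant $C^1$ norm tends to zero. The distance from $\Psi(r\sigma)$ to $C$ is $r(|\e||V^\perp(\sigma)|+O(\e^2))$, and $|\Psi(r\sigma)|=r(1+O(\e))$. As $J\sigma$ is normal to $C$, we have $V^\perp\not\equiv0$. This gives the rate. At the origin, $L$ has finite volume and its slices by small spheres have volume $O(r^{N-1})$. So it defines an integral current with no boundary at $0$. This current is calibrated, and hence minimizing \cite{HL}.
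\end{proof}

\subsection{The conormal cone of a focal submanifold}
A great circle normal to $M_+$ meets it again orthogonally after a distance $\pi/2$ \cite{Mun}. Hence $(x,\xi)\in UN_+$ if and only if $(\xi,x)\in UN_+$. For the FKM-type this is evident, since $\xi=Px$ and $x=P\xi$ for some $P$ in the Clifford sphere. The part of $C_+$ where $\operatorname{Re}z\ne0$ is the normal bundle of the cone over $M_+$, so it is smooth and embedded. By the symmetry, so is the part where $\operatorname{Im}z\neq0$. Thus $C_+$ is regular.

The shape operator of $M_+$ in the direction $\xi$ has the eigenvalues $0,1,-1$, with eigenspaces $V_0,V_+,V_-$ of dimensions $m_1,m_2,m_2$. Let $\{e_p\}$, $\{e_\alpha\}$, $\{e_\mu\}$ be orthonormal bases of these spaces, and let $\{n_b\}$ complete $\xi$ to an orthonormal basis of the normal space. As in \cite{CCJ} and \cite[\S2.1]{QTY}, there is a local coframe on $UN_+$ with
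$$dx=\omega^pe_p+\omega^\alpha e_\alpha+\omega^\mu e_\mu,\qquad d\xi=\omega^bn_b-\omega^\alpha e_\alpha+\omega^\mu e_\mu .$$
For $(\zeta_1,\zeta_2)\in\C^2$ it follows that
\begin{equation}\label{frame}
\begin{split}
d(\zeta_1x+\zeta_2\xi)={}&d\zeta_1\,x+d\zeta_2\,\xi+\zeta_1\omega^pe_p+\zeta_2\omega^bn_b\\
&+(\zeta_1-\zeta_2)\omega^\alpha e_\alpha+(\zeta_1+\zeta_2)\omega^\mu e_\mu .
\end{split}
\end{equation}
The vectors $x,\xi,e_p,n_b,e_\alpha,e_\mu$ form a unitary basis of $\C^N$ with determinant $\pm1$. Let $(\zeta_1,\zeta_2)$ run through a Lagrangian surface with angle $\Theta'$. Then, wherever $\zeta_1\zeta_2(\zeta_1^2-\zeta_2^2)\ne0$, the map $\zeta_1x+\zeta_2\xi$ is a Lagrangian immersion with angle
\begin{equation}\label{angle}
\Theta=\Theta'+m_1\arg(\zeta_1\zeta_2)+m_2\arg(\zeta_1^2-\zeta_2^2).
\end{equation}

Let $U(\rho_1,\rho_2)$ be even in each variable, with partial derivatives $U_1,U_2$. We use the Lagrangian surface $\zeta_1=\rho_1+iU_1$, $\zeta_2=i(\rho_2+iU_2)$. The resulting map is well defined on $C_+\setminus\{0\}$. Indeed, for real vectors $z',z''$ it is
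\begin{equation}\label{PsiU}
\Psi(z'+iz'')=\Big(1+i\frac{U_1}{\rho_1}\Big)z'+i\Big(1+i\frac{U_2}{\rho_2}\Big)z'',\qquad\rho_1=|z'|,\ \rho_2=|z''|.
\end{equation}
The coefficients are even in $\rho_1$ and $\rho_2$. By Whitney's theorem on even functions, $\Psi$ is regular also where $\rho_1\rho_2=0$, and its derivatives are controlled by finitely many derivatives of $U$.

Regard $U$ as a function on $\R^{m_1+1}\times\R^{m_1+1}$, invariant under $\Gamma=O(m_1+1)\times O(m_1+1)$, with $r^2=\rho_1^2+\rho_2^2$. Its Hessian $D^2U$ is the direct sum of the two-dimensional Hessian and the scalars $U_1/\rho_1$ and $U_2/\rho_2$, each repeated $m_1$ times. For small $U$, \eqref{angle} becomes
\begin{equation}\label{reduced}
\Theta-\frac{(m_1+1)\pi}2=\tr\arctan(D^2U)+m_2\arctan\frac{2rU_r}{r^2-|\nabla U|^2}.
\end{equation}
By continuity this holds also where $\rho_1\rho_2=0$. Taking $U=0$, we see that $C_+$ is special Lagrangian. The right side is odd in $U$, because the terms of even order coming from $V_+$ and $V_-$ have cancelled.

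Put $U=r^2u(t,\cdot)$ and $X=S^{2m_1+1}$. The linear part of \eqref{reduced} is
$$\Delta U+\frac{2m_2}{r}U_r=u_{tt}-(N+2)u_t+(\Delta_X+2N)u .$$
So the vanishing of \eqref{reduced} is an equation of the form \eqref{model}, with $q=3$ and trivial $\chi$.

\section{The obstruction for focal submanifolds}

In this section we determine the sign of $c$ for equation \eqref{reduced} and prove Theorem \ref{thm1}. Write $m=m_1$ and
$$\lambda=j(j+m)=m+m_2+1=N/2 .$$

\subsection{A formula for the obstruction}
On $X$ put $\rho_1=\cos\frac\theta2$ and $\rho_2=\sin\frac\theta2$, with $0\le\theta\le\pi$. On invariant functions $\Delta_X=4(\partial_\theta^2+m\cot\theta\,\partial_\theta)$. Hence the invariant part of $\ker(\Delta_X+2N)$ is spanned by the Gegenbauer polynomial $\vp$ of degree $j$ in $\cos\theta$, which satisfies
\begin{equation}\label{ode}
\vp''+my+\lambda\vp=0,\qquad y:=\vp'\cot\theta .
\end{equation}
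Note that $y$ is also a polynomial in $\cos\theta$. Put $\langle f\rangle=\int_0^\pi f\sin^m\theta\,d\theta$. Up to positive factors this is the integral of $f$ over $X$, and by \eqref{frame} it is also the integral over the link of $C_+$. Define
$$I_k=\langle\vp^{4-k}y^k\rangle,\qquad G_k=\langle\vp'^2\vp^{2-k}y^k\rangle .$$

\begin{lem}\label{gamma}
The number $\gamma=\frac3{32}\langle\vp\,Q_3(\vp)\rangle$, which has the sign of $c$, is given by
$$\gamma=3\lambda(2\lambda-2-m)G_0+2m(3\lambda-2-m)G_1+m(m-1)G_2 .$$
\end{lem}

\begin{proof}
We have
$$A:=\tfrac12D^2(r^2\vp)=\begin{pmatrix}\vp&\vp'\\ \vp'&\vp+2\vp''\end{pmatrix}\oplus\big(\vp-\vp'\tan\tfrac\theta2\big)\mathrm{Id}_m\oplus\big(\vp+\vp'\cot\tfrac\theta2\big)\mathrm{Id}_m$$
and $|\nabla(r^2\vp)|^2=4r^2(\vp^2+\vp'^2)$. Expanding \eqref{reduced} gives
$$\tfrac38Q_3(\vp)=-\tr A^3+m_2(6\vp\vp'^2-2\vp^3).$$
Put $\kappa=2\lambda-1$. From \eqref{ode} and $\cot\frac\theta2-\tan\frac\theta2=2\cot\theta$ we obtain
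\begin{equation*}
\begin{split}
-\tr A^3={}&(\kappa^3-1-2m)\vp^3+6m_2\vp\vp'^2\\
&+6m(\kappa^2-1)\vp^2y+12m(m\kappa-1)\vp y^2+8m(m^2-1)y^3 .
\end{split}
\end{equation*}
Equation \eqref{ode} also yields
$$(\vp'\sin^m\theta)'=-\lambda\vp\sin^m\theta,\qquad\vp'y'=-\vp'^2-(m+1)y^2-\lambda\vp y .$$
Integrating the derivative of $\vp'\vp^{3-k}y^k\sin^m\theta$ for $k=0,1,2$, we find
\begin{align*}
\lambda I_0&=3G_0,\\
2\lambda I_1+(m+1)I_2&=2G_1-G_0,\\
3\lambda I_2+2(m+1)I_3&=G_2-2G_1 .
\end{align*}
The terms of $-\langle\vp\tr A^3\rangle$ containing $y$ equal $12m(\lambda-1)$ times the second left side plus $4m(m-1)$ times the third. Moreover $\kappa^3-1-2m-2m_2=4\lambda(\lambda-1)\kappa$. Therefore
\begin{equation*}
\begin{split}
4\gamma={}&12(\lambda-1)\kappa G_0+12m_2G_0\\
&+12m(\lambda-1)(2G_1-G_0)+4m(m-1)(G_2-2G_1).
\end{split}
\end{equation*}
Inserting $m_2=\lambda-m-1$ gives the formula.
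\end{proof}

\subsection{The case $j=2$}
Here $\lambda=2(m+2)$, and we may take $\vp=\cos^2\theta-\frac1{m+2}$, so that $y=-2\cos^2\theta$. Lemma \ref{gamma} gives
$$\gamma=\Big\langle\vp'^2\big((2m^2+28m+72)\cos^4\theta-(16m+72)\cos^2\theta+18\big)\Big\rangle .$$
For the weight $\vp'^2\sin^m\theta$, the mean values of $\cos^2\theta$ and $\cos^4\theta$ are $\frac3{m+6}$ and $\frac{15}{(m+6)(m+8)}$. Hence
\begin{equation}\label{j2}
\gamma=\frac{72(m+3)}{(m+6)(m+8)}\langle\vp'^2\rangle>0 .
\end{equation}

\subsection{The case of large $j$}
Fix $m\geq2$, and normalize $\vp=\vp_{j,m}$ by $\vp(0)=1$. We recall three classical facts (\cite{Sze}, \S4.7 and Theorems 7.32.2 and 8.1.1):
\begin{itemize}
\item[(a)] $\vp_{j,m}'=-\frac{\lambda}{m+1}\sin\theta\;\vp_{j-1,m+2}$;
\item[(b)] $|\vp_{j,m}(\theta)|\le C_m(1+j\theta)^{-m/2}$ for $0\le\theta\le\pi/2$;
\item[(c)] as $j\to\infty$, $\vp_{j,m}(s/j)$ converges locally uniformly on $\C$ to the entire solution $f$ of $f''+\frac msf'+f=0$ with $f(0)=1$.
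\end{itemize}
Put $\theta=s/\sqrt\lambda$. Then $\vp$, $\vp'/\sqrt\lambda$ and $y/\lambda$ converge to $f$, $f'$ and $f'/s$. For $\theta\le\pi/2$ they are all $O((1+s)^{-m/2})$, uniformly in $j$. The integrands of the $G_k$ are symmetric about $\theta=\pi/2$, and $s^m(1+s)^{-2m}$ is integrable. By dominated convergence,
\begin{equation}\label{limit}
\lim_{j\to\infty}\tfrac12\lambda^{(m-5)/2}\gamma=6g_0+6mg_1+m(m-1)g_2,
\end{equation}
where
$$g_k=\int_0^\infty f'^2f^{2-k}(f'/s)^ks^m\,ds .$$

Let $a=\int_0^\infty f^4s^m\,ds$ and $b=\int_0^\infty f'^4s^m\,ds$. The four functions
$$s^mf^3f',\qquad s^mff'^3,\qquad s^{m-1}f'^4,\qquad s^{m+1}(f^2+f'^2)^2$$
vanish at $0$ and at $\infty$. Integrating their derivatives, we get in turn
\begin{gather*}
a=3g_0,\qquad b=3g_0+2mg_1,\qquad(3m+1)g_2=-4g_1,\\
(m+1)(a+2g_0+b)=4m(g_0+b).
\end{gather*}
It follows that
$$b=\frac{m+5}{3m-1}g_0,\qquad mg_1=-\frac{4(m-1)}{3m-1}g_0,\qquad mg_2=\frac{16(m-1)}{9m^2-1}g_0 .$$
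So the limit \eqref{limit} equals
\begin{equation}\label{sign}
\frac{2(17+8m-m^2)}{9m^2-1}\,g_0 .
\end{equation}
Since $g_0>0$, it is positive for $2\le m\le9$ and negative for $m\geq10$.

\subsection{Proof of Theorem \ref{thm1}}
Choose $j_0(m)$ so that $\gamma$ has the sign of \eqref{sign} for $j\ge j_0(m)$. Together with \eqref{j2}, this gives $c<0$ in case (i) and $c>0$ in case (ii).

Lemma \ref{slow} provides an invariant solution $u$, for $r$ near $0$ in case (i) and for $r$ near $\infty$ in case (ii). With $U=r^2u$, the map \eqref{PsiU} is special Lagrangian by \eqref{reduced}. It has the expansion required in Lemma \ref{geometry}, with $\langle V,J\sigma\rangle=2\vp$. That lemma gives the assertions about $L$.

Finally, take $U=\e r^2\vp$ with $\e$ constant. This is a family of Lagrangian cones with angle $\Theta_0+\e^3Q_3(\vp)+O(\e^5)$. So $\vp\in K$, and $Q_3(\vp)$ is not orthogonal to $\vp$ on the link. By Lemma \ref{obstruction}, $C_+$ is not Jacobi integrable. \hfill$\square$

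\section{Homogeneous cones}

This section proves Theorem \ref{thm2}. We use twisted products of special Legendrian submanifolds, as in \cite{CLU} and \cite{HK}. Let $N=n_1+\dots+n_k$. For each $a$, let $\Sigma_a\subset S^{2n_a-1}$ be either the torus $T^{n_a-1}$ or, if $n_a\geq2$, the real sphere $S^{n_a-1}$. A point $\sigma_a\in\Sigma_a$ and an orthonormal basis of its tangent space form a unitary basis, whose determinant is constant up to sign. Let $w$ run through a Lagrangian submanifold of $(\C\setminus\{0\})^k$. As in \eqref{frame}, the map $(w_1\sigma_1,\dots,w_k\sigma_k)$ is then a Lagrangian immersion, with angle
\begin{equation}\label{angle2}
\Theta=\arg\det(d\log w)+\sum_an_a\arg w_a+\mathrm{const}.
\end{equation}

Give $\R^k$ the inner product $\sum n_a\theta_a\theta_a'$. Let $\mathfrak h$ be the orthogonal complement of $\mathbf 1=(1,\dots,1)$, and $\Pi$ the projection onto $\mathfrak h$. For a function $u(t,\theta)$ on $\R\times\mathfrak h$, denote by $u_a=\partial_au$ the $a$-th component of its gradient $\nabla u\in\mathfrak h$. Thus $\partial_a$ is the derivative along $\Pi e_a/n_a$, where $e_a$ is the $a$-th coordinate vector, and $\Delta_{\mathfrak h}=\sum n_a\partial_a^2$. Put
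\begin{equation}\label{w}
w_a=r\sqrt{\frac{n_a(1+u_a)}N}\;e^{i(\theta_a-v/N)},\qquad v=u-\tfrac12u_t .
\end{equation}
Then $\sum|w_a|^2\,d\arg w_a=d(r^2u_t)/2N$ is exact, so $w$ is Lagrangian.

For $u=0$ we obtain a cone $C$. Its link $\Sigma$ is an orbit of a compact connected subgroup of $U(N)$, so $C$ is regular. If all the $\Sigma_a$ are tori, then $C=C^N_{HL}$. When $\theta$ and $\theta+\tau$ occur in two representations of the same point of $\Sigma$, we have
\begin{equation}\label{periods}
\tau_a\in\tfrac{2\pi}{n_a}\Z\ \text{ if $\Sigma_a$ is a torus},\qquad\tau_a\in\pi\Z\ \text{ if $\Sigma_a$ is a sphere}.
\end{equation}
If $u$ is invariant under all such $\tau\in\mathfrak h$, the immersion descends to the map
\begin{equation}\label{Psiu}
\Psi(z_1,\dots,z_k)=e^{-iv/N}\big(\sqrt{1+u_1}\,z_1,\dots,\sqrt{1+u_k}\,z_k\big),\qquad z_a\in\C^{n_a},
\end{equation}
defined on $C\setminus\{0\}$.

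Let $M$ be the endomorphism of $\C^k$ with $M\mathbf 1=-\partial_t\log w$ and $MY=-i\partial_Y\log w$ for $Y\in\mathfrak h$. It is the identity when $u=0$. By \eqref{angle2},
$$\Theta-\Theta_0=-v+\operatorname{Im}\log\det M$$
for a constant $\Theta_0$. In particular, $C$ is special Lagrangian. The linear part of the right side is $-v+v_t/N-\frac12\Delta_{\mathfrak h}u$, and hence
\begin{equation}\label{reduced2}
-2N(\Theta-\Theta_0)=u_{tt}-(N+2)u_t+(N\Delta_{\mathfrak h}+2N)u+Q(u).
\end{equation}
Here $Q$ vanishes to second order and is invariant under translations in $t$ and $\theta$. It commutes with the permutations of indices that preserve the $n_a$. It also commutes with $u(t,\theta)\mapsto-u(t,-\theta)$, which replaces $w$ and $M$ by their complex conjugates at $-\theta$.

Suppose now that $u$ does not depend on $t$. Then $M\mathbf 1=\mathbf 1$, so $\det M$ is the determinant of $\mathrm{Id}-\frac i2\Pi DH$ on $\mathfrak h\otimes\C$. Here $H$ is the Hessian of $u$ and $D=\operatorname{diag}\big((1+u_a)^{-1}\big)$. Up to terms of order four,
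\begin{equation}\label{expansion}
\frac1NQ(u)=-\sum_an_au_au_{aa}+\sum_an_au_a^2u_{aa}-\frac1{12}\tr H^3 .
\end{equation}

\subsection{Three equal factors}
Let $n_1=n_2=n_3=3p^2$, with a fourth factor of dimension $n_4=N-9p^2$ if this number is positive. Define
$$\xi_b=p(3\theta_b-\theta_1-\theta_2-\theta_3),\qquad b=1,2,3 .$$
We choose $p$ and the factors so that every translation \eqref{periods} preserves the $\xi_b$ modulo $2\pi$.

\vspace{1mm}
1). If $N\geq9$ is a multiple of $3$, take $p=1$, $\Sigma_1=\Sigma_2=\Sigma_3=T^2$, and a sphere for $\Sigma_4$. Then $3\tau_b\in2\pi\Z$. Moreover $\tau_1+\tau_2+\tau_3=-\frac{n_4}3\tau_4$ lies in $\frac{2\pi}3\Z\cap\pi\Z=2\pi\Z$. (For $N=9$ this sum is zero.)

2). If $N\geq36$, take $p=2$, $\Sigma_1=\Sigma_2=\Sigma_3=S^{11}$, and a torus for $\Sigma_4$. Then $p\tau_b\in2\pi\Z$ for $b=1,2,3$.
\vspace{1mm}

We restrict \eqref{reduced2} to functions on the two-dimensional torus
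$$X=\{\xi\in(\R/2\pi\Z)^3\mid\xi_1+\xi_2+\xi_3=0\},$$
with the flat metric for which $\Delta_X=N\Delta_{\mathfrak h}$. We have $|\nabla\xi_b|^2=2$ and $\langle\nabla\xi_1,\nabla\xi_2\rangle=-1$. So $-\Delta_X$ has the eigenvalue $2N(\alpha^2-\alpha\beta+\beta^2)$ on $e^{i(\alpha\xi_1+\beta\xi_2)}$, and $\ker(\Delta_X+2N)$ is spanned by the $\cos\xi_b$ and $\sin\xi_b$. Let $\Gamma$ be generated by the cyclic permutation, with $\chi=1$, and by $\xi\mapsto-\xi$, with $\chi=-1$. The invariant part of the kernel is spanned by
$$\vp=\sin\xi_1+\sin\xi_2+\sin\xi_3 .$$

We have $\vp_4=0$ and $3p\,\vp_1=2\cos\xi_1-\cos\xi_2-\cos\xi_3$, with cyclic analogues. The only cubic monomial in the $\cos\xi_b$ with non-zero mean is $\cos\xi_1\cos\xi_2\cos\xi_3$, and its mean is $\frac14$. So $(3p\,\vp_a)^3$ has mean $3$ for $a\le3$. By \eqref{expansion} and an integration by parts,
$$c=-N\sum_an_a\int_X\vp\,\vp_a\vp_{aa}=\frac N2\sum_an_a\int_X\vp_a^3>0 .$$

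Lemma \ref{slow}, with $q=2$, gives a solution $u$ for $r$ near $0$. The map \eqref{Psiu} satisfies the assumptions of Lemma \ref{geometry}, with $\langle V,J\sigma\rangle=-\vp/N$. This proves (i) of Theorem \ref{thm2}.

For constant $\e$, the function $u=\e\vp$ gives Lagrangian cones with angle $\Theta_0-\e^2Q_2(\vp)/2N+O(\e^3)$. In particular $\vp\in K$. By homogeneity, the volume of $\Sigma$ projects to a translation-invariant measure on $X$. Since $c\neq0$, Lemma \ref{obstruction} shows that $C$ is not Jacobi integrable. For $N=9$, this cone is $C^9_{HL}$.

\subsection{Two equal factors}
Let $n_1=n_2=4$. For $N=8$ take $\Sigma_1=\Sigma_2=T^3$, so that $C=C^8_{HL}$. For $N>8$ take $\Sigma_1=\Sigma_2=S^3$, and a torus with $n_3=N-8$ as third factor. Put $\xi=2\theta_1-2\theta_2$. In both cases the translations \eqref{periods} preserve $\xi$ modulo $2\pi$; for $N=8$, note that $\xi=4\theta_1$ on $\mathfrak h$.

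Here $|\nabla\xi|^2=2$, so $\vp=\cos\xi$ satisfies $(N\Delta_{\mathfrak h}+2N)\vp=0$. For a function $u(\xi)$ we have
$$u_1=-u_2=\tfrac12u',\qquad u_3=0,\qquad u_{11}=u_{22}=\tfrac14u'',\qquad\tr H^3=8u''^3 .$$
Thus the quadratic terms of \eqref{expansion} cancel, as they did for $V_+$ and $V_-$, and
$$Q(\e\vp)=N\e^3\big(\tfrac23\cos^3\xi-\tfrac12\cos\xi\sin^2\xi\big)+O(\e^4).$$
In particular $\vp\in K$. The product of the bracket with $\cos\xi$ has mean $\frac14-\frac1{16}\ne0$ on $\Sigma$. By Lemma \ref{obstruction}, $C$ is not Jacobi integrable. This completes the proof of (ii) and (iii) of Theorem \ref{thm2}. \hfill$\square$

\end{document}
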